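\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Geodesic divisors and K\"ahler groups with property (T)]{Totally geodesic divisors on orthogonal Shimura varieties and K\"ahler groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compact orthogonal Shimura varieties are quotients of the Lie ball, and they carry totally geodesic divisors. We prove that in dimension at least five the fundamental group of the complement of any smooth totally geodesic divisor has Kazhdan's property (T). By killing powers of the meridians we obtain smooth projective surfaces whose fundamental groups have property (T) and are acylindrically hyperbolic.
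\end{abstract}

\maketitle

\section{Introduction}

Few infinite K\"ahler groups are known to have Kazhdan's property (T) (see \cite{ABCKT} and \cite{BHV} for these two notions). The classical examples are Hermitian lattices of higher rank and some of their extensions with finite or nilpotent kernel, see \cite{Toledo90}, \cite{CK}. Such lattices are far from being negatively curved: their normal subgroups are finite or of finite index \cite{Margulis}, and their quasimorphisms are bounded \cite{BM}. In the other direction, negative curvature imposes strong restrictions on a K\"ahler group \cite{DG}. The negatively curved K\"ahler manifolds of \cite{MostowSiu} and \cite{ST} have fundamental groups with unbounded representations in $PU(n,1)$, which rules out property (T). One is led to ask whether an infinite K\"ahler group with property (T) can be word hyperbolic, or at least acylindrically hyperbolic in the sense of \cite{Osin}.

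We give a positive answer to the second question. The groups come from the Lie ball $\DD_n$, the Hermitian symmetric space of $SO_0(n,2)$, where $n\geq3$. Let $X=\Gamma\backslash\DD_n$ be its quotient by a torsion-free cocompact lattice and let $D\subset X$ be a non-empty smooth divisor, each of whose components is a quotient of a standard copy of $\DD_{n-1}$. We call $D$ a \emph{geodesic divisor}. Put
\[
G=\pi_1(X\setminus D),
\]
and for $N\geq2$ let $G_N$ be the quotient of $G$ by the normal subgroup generated by the $N$-th powers of the meridians of $D$. It is among the groups $G$ that Toledo \cite{Toledo93} found the first projective groups which are not residually finite.

The lattice $\Gamma$ has property (T), but it is the quotient of $G$ by a very large subgroup. Our first result is that property (T) nevertheless passes to $G$:

\begin{thm}\label{thm:main}
If $n\geq5$, then $G=\pi_1(X\setminus D)$ has property (T) for every geodesic divisor $D$. In particular all the groups $G_N$ have property (T).
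\end{thm}

In lower dimension we need a condition on the \emph{width} of $D$, that is, on the radius of its largest tubular neighborhood.

\begin{thm}\label{thm:wide}
For every $n\geq3$ there is a constant $R_n$ with the following property. If $D$ has width greater than $R_n$, then $G_N$ has property (T) for every $N$. If moreover $n\geq4$, then $G$ has property (T).
\end{thm}

Geodesic divisors of arbitrarily large width exist in every dimension (see Proposition \ref{prop:examples}). Turning to the geometry of the groups $G_N$, we show:

\begin{thm}\label{thm:rankone}
For $N\geq2$, the group $G_N$ is the fundamental group of a smooth projective surface. It acts properly and cocompactly on a ${\rm CAT}(0)$ space and contains a rank one isometry of that space. Consequently there exist infinitely many pairwise non-isomorphic projective groups which have property (T) and are acylindrically hyperbolic.
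\end{thm}

In contrast with lattices of higher rank, each $G_N$ has an infinite dimensional space of homogeneous quasimorphisms \cite{BF}, and every countable group embeds in one of its quotients \cite{DGO}. The same is then true of $G$.

Our groups are not word hyperbolic (see Remark \ref{rem:nothyperbolic}), and we do not settle the first of the two questions above. Let us also mention another possible source of examples. The quotients of mapping class groups by suitable large powers of Dehn twists are acylindrically hyperbolic \cite{DHS}. They are fundamental groups of projective orbifolds, and they have property (T) whenever the mapping class group does. Our results are independent of that question.

The proofs combine Hodge theory with the theory of automorphic forms. As in \cite{Mok95} and \cite{KS}, a failure of property (T) produces a holomorphic one-form with values in a flat Hilbert bundle. On $X$ itself such a form is zero, by the methods of Matsushima \cite{Matsushima} and Mok \cite{Mok89}. On $X\setminus D$ it may have poles of fractional order, and these are the main difficulty. We observe that the polar part is an automorphic form on $D$ whose weights lie between $0$ and $1$. For $n\geq5$ this interval is contained in the gap of the Wallach set \cite{Wallach}, \cite{VR}, and so the polar part vanishes.

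The plan is the following. In Section \ref{sec:divisors} we describe geodesic divisors and their neighborhoods. In Section \ref{sec:forms} we study holomorphic one-forms on the complement and prove Theorems \ref{thm:main} and \ref{thm:wide}. Section \ref{sec:orbifold} deals with the projectivity and the geometry of the groups $G_N$. In Section \ref{sec:examples} we give arithmetic examples and complete the proof of Theorem \ref{thm:rankone}. We also obtain there smooth divisors in simply connected manifolds whose complements have infinite Kazhdan fundamental groups.

\section{Geodesic divisors on quotients of the Lie ball}\label{sec:divisors}

\subsection{The Lie ball.}\label{sub:lieball}

Let $n\geq3$. We equip $\RR^{n+2}$ with the form
\[
(x,y)=x_1y_1+\dots+x_ny_n-x_{n+1}y_{n+1}-x_{n+2}y_{n+2}
\]
and extend it bilinearly to $\CC^{n+2}$. For $Z\in\CC^n$ write $Z\cdot Z=\sum Z_k^2$ and
\[
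h(Z)=1-2|Z|^2+|Z\cdot Z|^2 .
\]
The \emph{Lie ball} is $\DD=\DD_n=\{Z\in\CC^n:|Z|<1,\ h(Z)>0\}$. The vector
\[
x(Z)=\Big(Z,\ \frac{1+Z\cdot Z}{2},\ \frac{i(1-Z\cdot Z)}{2}\Big)
\]
satisfies $(x,x)=0$ and $(x,\bar x)=-h/2$. This identifies $\DD$ with one of the two components of $\{[x]:(x,x)=0,\ (x,\bar x)<0\}$. The group $S=SO_0(n,2)$ acts transitively on $\DD$, and the equation $g\,x(Z)=j(g,Z)\,x(gZ)$ defines a nowhere vanishing holomorphic function $j(g,\cdot)$. We have
\begin{equation}\label{eq:h}
h(gZ)=|j(g,Z)|^{-2}h(Z).
\end{equation}
The invariant K\"ahler form $\omega=-i\partial\bar\partial\log h$ defines the symmetric metric. This metric has non-positive curvature and rank two, and it is Einstein with negative constant $-\kappa$. The stabilizer $K=SO(n)\times SO(2)$ of the origin acts linearly on $\CC^n$.

On the slice $Z_1=\dots=Z_{n-2}=0$ we use the coordinates
\[
t_1=Z_{n-1}+iZ_n,\qquad t_2=Z_{n-1}-iZ_n .
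\]
There $h=(1-|t_1|^2)(1-|t_2|^2)$, and the slice is a totally geodesic bidisc $\Delta\times\Delta$ with a product metric. The subgroup $SO_0(2,2)\subset S$ acts on it through ${\rm Aut}(\Delta)\times{\rm Aut}(\Delta)$.

\subsection{Mirrors and geodesic divisors.}

A \emph{mirror} is a hypersurface
\[
M_v=\{Z\in\DD:(x(Z),v)=0\},\qquad v\in\RR^{n+2},\quad(v,v)=1 .
\]
Mirrors are totally geodesic, and $S$ permutes them transitively. Let $\Gamma\subset S$ be a torsion-free cocompact lattice. The manifold $X=\Gamma\backslash\DD$ has ample canonical class, so it is projective.

\begin{defn}
A \emph{geodesic divisor} is a non-empty smooth divisor $D\subset X$, not necessarily connected, whose inverse image in $\DD$ is a union of mirrors. These mirrors are pairwise disjoint. Half of the least distance between two of them is the \emph{width} of $D$.
\end{defn}

We put $U=X\setminus D$ and denote by $r$ the distance to $D$. For $R$ smaller than the width, $\{r\leq R\}$ is a disc bundle over $D$.

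For computations near a component of $D$ we may assume that it is covered by the mirror $M=M_{e_n}$. We then write
\[
m=n-1,\qquad Z=(w,z)\in\CC^m\times\CC ,
\]
so that $M=\{z=0\}$ is the Lie ball $\DD_m$. The stabilizer $H=SO_0(m,2)$ of $e_n$ is transitive on $M$. Since $z=(x(Z),e_n)$, we have
\begin{equation}\label{eq:z}
z(gZ)=j(g,Z)^{-1}z(Z)\qquad(g\in H).
\end{equation}

\begin{lem}\label{lem:distance}
The distance $r$ to $M$ satisfies $\sinh^2r=4|z|^2/h$. In particular $\omega=i\partial\bar\partial(2\log\sinh r)$ on $\DD\setminus M$.
\end{lem}

\begin{proof}
Both sides are $H$-invariant, by \eqref{eq:h} and \eqref{eq:z}. It is therefore enough to compare them on the disc $\{w=0\}$, which is the union of the geodesics normal to $M$ at the origin. There $h=(1-|z|^2)^2$ and the metric is $4|dz|^2/(1-|z|^2)^2$, so $\sinh r=2|z|/(1-|z|^2)$.
\end{proof}

\subsection{The fundamental group of a punctured tube.}\label{sub:tube}

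Passing to a subgroup of finite index in $\Gamma$ does not change the width, and it replaces $G$ and $G_N$ by subgroups of finite index. This does not affect property (T). Until the end of Section \ref{sec:forms} we therefore assume that $\Gamma$ is neat (see \cite[\S17]{Borel}), so that none of its elements has the eigenvalue $-1$. The stabilizer $\Gamma_M$ of $M$ is then a cocompact lattice in $H$.

Let $P$ be the fundamental group of a punctured tubular neighborhood of the component $D_0=\Gamma_M\backslash M$ of $D$. Since $D_0$ is aspherical and its normal bundle is oriented, there is a central extension
\[
1\to\ZZ\to P\to\Gamma_M\to1 ,
\]
whose kernel is generated by the meridian $\mu$.

\begin{lem}\label{lem:P}
If $n\geq4$, then $P$ has property (T).
\end{lem}

\begin{proof}
The group $H$ is simple of rank two, so $\Gamma_M$ has property (T) and finite abelianization. By \eqref{eq:h} and \eqref{eq:z}, the function $|z|^2/h(w)$ defines a hermitian metric on the normal bundle of $D_0$. The Euler class of this bundle is therefore $-[\omega]/2\pi\neq0$ in $H^2(D_0,\RR)$. By the Gysin sequence, $\mu$ has finite order in $H_1(P,\ZZ)$, and so $H_1(P,\ZZ)$ is finite. A central extension of a Kazhdan group has property (T) as soon as its abelianization is finite, by a theorem of Serre \cite[Theorem 1.7.11]{BHV}.
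\end{proof}

\section{Holomorphic one-forms on the complement and property (T)}\label{sec:forms}

\subsection{From cocycles to holomorphic forms.}

A \emph{flat Hilbert bundle} $E$ on $U$ is the bundle associated with a unitary representation $\pi$ of $G$ on a separable Hilbert space $\HH$. In a local flat orthonormal frame, an $E$-valued form $\alpha$ is a sequence $(\alpha_k)$ of ordinary forms. If $\alpha$ has type $(1,0)$, then
\[
\Theta_\alpha=i\sum_k\alpha_k\wedge\bar\alpha_k
\]
is a globally defined semipositive $(1,1)$-form, which is closed if $\alpha$ is closed. There is a constant $c_n>0$ such that
\begin{equation}\label{eq:Theta}
\Theta_\alpha\wedge\omega^{n-1}=c_n|\alpha|^2\,{\rm vol}.
\end{equation}
Unless otherwise stated, norms and integrals refer to $\omega$.

We use the following characterization of property (T). Its first half is due to Delorme (see \cite[Theorem 2.12.4]{BHV}). Its second half is due to Shalom \cite{Shalom}, after \cite{Mok95} and \cite{KS}.

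\begin{thm}\label{thm:shalom}
Let $\Lambda$ be a finitely generated group. If $\Lambda$ has property (T), then every affine isometric action of $\Lambda$ on a Hilbert space has a fixed point. Otherwise, $\Lambda$ has an affine action on a separable complex Hilbert space, with unitary linear part, for which there is no sequence of points $y_k$ such that $\|\lambda y_k-y_k\|\to0$ for all $\lambda\in\Lambda$.
\end{thm}

\begin{prop}\label{prop:form}
Let $\Lambda=G_N$, or let $\Lambda=G$ and $n\geq4$. If $\Lambda$ does not have property (T), then there is a non-zero closed holomorphic one-form $\alpha$ on $U$, with values in a flat Hilbert bundle, such that $\int_U|\alpha|^2<\infty$.
\end{prop}

\begin{proof}
Suppose first that $\Lambda=G$. The action given by Theorem \ref{thm:shalom} defines a flat bundle of affine spaces over $U$, modeled on a flat Hilbert bundle $E$. By Lemma \ref{lem:P} and the first half of Theorem \ref{thm:shalom}, the affine bundle has a parallel section over the punctured tube around each component of $D$. A partition of unity gives a smooth section $u$ over $U$ which is parallel near $D$. The $E$-valued form $du$ is closed and has compact support.

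The quasi-projective manifold $U$ has a complete K\"ahler form. After adding $\omega$ to it we get a complete K\"ahler form $\omega'\geq\omega$. In the space of $E$-valued one-forms which are square integrable for $\omega'$, let $\theta$ be the projection of $du$ to the orthogonal complement of $dC_c^\infty(U,E)$. Then
\[
\theta=\lim d(u-\varphi_k)\quad\text{in }L^2,\qquad\varphi_k\in C_c^\infty(U,E),
\]
and $\theta$ is weakly closed and coclosed. Its coordinates in a flat frame are ordinary harmonic forms. The interior elliptic estimates, summed over the coordinates, show that $\theta$ is smooth.

The Laplacian preserves types, so $\theta^{1,0}$ and $\theta^{0,1}$ are harmonic and square integrable. Since $\omega'$ is complete, the usual cut-off argument shows that they are closed (see \cite[\S1.1]{Gromov91}; flat unitary coefficients do not change the computation). Thus $\theta^{1,0}$ and the conjugate of $\theta^{0,1}$ are closed holomorphic forms, with values in $E$ and $\bar E$ respectively. They are also square integrable for $\omega$, by \eqref{eq:Theta} and the inequality $\Theta_\alpha\wedge\omega^{n-1}\leq\Theta_\alpha\wedge(\omega')^{n-1}$.

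It remains to see that $\theta\neq0$. Suppose that $\theta=0$, and regard $u_k=u-\varphi_k$ as an equivariant map to $\HH$ from the Galois covering of $U$ with group $\Lambda$. Fix a small ball $B$ in this covering and let $y_k$ be the mean of $u_k$ on $B$. For $\lambda\in\Lambda$, the point $\lambda y_k$ is the mean of $u_k$ on $\lambda B$. We apply the Poincar\'e inequality on a connected, relatively compact smooth domain containing $B\cup\lambda B$. As $du_k\to0$ in $L^2$, it gives $\|\lambda y_k-y_k\|\to0$. This contradicts the choice of the action.

Suppose now that $\Lambda=G_N$. This is the fundamental group of the compact orbifold $\mathcal X$ with underlying space $X$ and with charts $(w,t)\mapsto(w,t^N)$ along $D$. Let $f$ be a section of $\OO_X(D)$ with divisor $D$, and choose a hermitian metric on this line bundle. For small $\varepsilon>0$, the form
\[
\omega'=2\omega+\varepsilon\, i\partial\bar\partial|f|^{2/N}
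\]
is an orbifold K\"ahler form with $\omega'\geq\omega$. We repeat the argument on $(\mathcal X,\omega')$, taking for $u$ any smooth section of the affine orbifold bundle. Since $\mathcal X$ is compact, Lemma \ref{lem:P} is not needed. Finally we restrict the resulting form to $U$.
\end{proof}

\subsection{An integral inequality.}

The next statement is a version with cut-off functions of Matsushima's vanishing theorem. We prove it by Mok's method of integrating along the directions in which the bisectional curvature vanishes, see \cite{Mok89}.

\begin{prop}\label{prop:inequality}
For every $n\geq3$ there is a constant $C_n$ with the following property. Let $\alpha$ be a closed holomorphic one-form on $U$ with values in a flat Hilbert bundle, and let $\chi$ be a real Lipschitz function with compact support in $U$. Then
\[
\int_U\chi^2|\alpha|^2\leq C_n\int_U|d\chi|^2|\alpha|^2 .
\]
\end{prop}

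\begin{proof}
The letter $C$ denotes constants which depend only on $n$. Since $\alpha$ is holomorphic and closed, $\nabla\alpha$ is a symmetric bilinear form on the holomorphic tangent bundle, with values in $E$.

Let $\xi_1=(e_{n-1}-ie_n)/2$ and $\xi_2=(e_{n-1}+ie_n)/2$ be the vectors $\partial/\partial t_1$ and $\partial/\partial t_2$ at the origin. On the inverse image of $U$ in $\Gamma\backslash S$ we consider the functions
\[
a(g)=\|\alpha(g_*\xi_2)\|^2,\qquad b(g)=\|\nabla\alpha(g_*\xi_1,g_*\xi_2)\| .
\]
Fix $g$ and a flat trivialization of $E$ near $g\cdot0$. For small $t$, let $\sigma(t)\in\HH$ be the value of $g^*\alpha$ on the vector $\partial/\partial t_2$ at the point $(t,0)$ of the bidisc. The function $\sigma$ is holomorphic. The field $\partial/\partial t_2$ is parallel along $\Delta\times\{0\}$, so $\|\sigma'(0)\|=b(g)$.

Let $V_1,V_2$ be the elements of the Lie algebra of $SO_0(2,2)$ which act trivially on the second factor and generate the transvections along the real and the imaginary diameter of the first factor. We normalize them by
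\[
\exp(\tau V_1)\cdot0=(\tanh\tau,0),\qquad\exp(\tau V_2)\cdot0=(i\tanh\tau,0).
\]
Then $a(g\exp\tau V_1)=\|\sigma(\tanh\tau)\|^2$ and $a(g\exp\tau V_2)=\|\sigma(i\tanh\tau)\|^2$. It follows that
\[
(V_1^2+V_2^2)a=4b^2,\qquad|V_ka|\leq2b\sqrt a\quad(k=1,2).
\]
The vector fields $V_k$ preserve the Haar measure of $\Gamma\backslash S$. Integrating by parts we find
\[
4\int\chi^2b^2=-2\sum_k\int\chi\,(V_k\chi)(V_ka)\leq C\int|\chi|\,b\,|d\chi|\,|\alpha| .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:b}
\int_{\Gamma\backslash S}\chi^2b^2\leq C\int_{\Gamma\backslash S}|d\chi|^2|\alpha|^2 .
\end{equation}

We claim that the hermitian form $Q\mapsto\int_K|Q(k\xi_1,k\xi_2)|^2dk$ is positive definite on the space of symmetric bilinear forms on $\CC^n$. If it vanishes at $Q$, then $Q(v,v)+Q(v',v')=0$ for every orthonormal pair $v,v'\in\RR^n$. Since $n\geq3$, every unit vector $v$ belongs to an orthonormal triple. The three resulting equations give $Q(v,v)=0$, and so $Q=0$.

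We apply the claim to each coordinate of $\nabla\alpha$. Integration along the fibers of $\Gamma\backslash S\to X$ then turns \eqref{eq:b} into
\begin{equation}\label{eq:nabla}
\int_U\chi^2|\nabla\alpha|^2\leq C\int_U|d\chi|^2|\alpha|^2 .
\end{equation}

The form $\alpha$ is closed and coclosed, so Bochner's formula reads
\[
\tfrac12\,{\rm div\,grad}\,|\alpha|^2=|\nabla\alpha|^2-\kappa|\alpha|^2 .
\]
Multiplying by $\chi^2$ and integrating, we get
\begin{align*}
\kappa\int_U\chi^2|\alpha|^2&\leq\int_U\chi^2|\nabla\alpha|^2+2\int_U|\chi|\,|d\chi|\,|\alpha|\,|\nabla\alpha|\\
&\leq2\int_U\chi^2|\nabla\alpha|^2+\int_U|d\chi|^2|\alpha|^2 .
\end{align*}
Together with \eqref{eq:nabla}, this proves the proposition.
\end{proof}

\subsection{Divisors of large width.}

We define $R_n>2$ by
\[
\cosh R_n=(C_n+2)\cosh2 .
\]
By Lemma \ref{lem:distance}, the form $\omega$ has a primitive on the punctured tube which is bounded for $r\geq1$. As in Gromov's work \cite{Gromov91}, this forces holomorphic forms to grow.

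\begin{prop}\label{prop:wide}
If $D$ has width greater than $R_n$, then every closed holomorphic one-form $\alpha$ on $U$ with values in a flat Hilbert bundle is zero.
\end{prop}

\begin{proof}
Put $d^c=\frac i2(\bar\partial-\partial)$ and $\rho=2\log\sinh r$, so that $dd^c\rho=\omega$ for $0<r\leq R_n$. For $0<t\leq R_n$ let
\[
\Phi(t)=\int_{\{r=t\}}d^c\rho\wedge\Theta_\alpha\wedge\omega^{n-2},
\]
where $\{r=t\}$ is oriented as the boundary of $\{r\leq t\}$. By Stokes' theorem and \eqref{eq:Theta},
\begin{equation}\label{eq:Phi}
\Phi(t')-\Phi(t)=c_n\int_{\{t\leq r\leq t'\}}|\alpha|^2\qquad(t<t').
\end{equation}
Since $|dr|=1$, we have $0\leq dr\wedge d^cr\leq\omega/2$. Therefore
\[
0\leq dr\wedge d^c\rho\wedge\Theta_\alpha\wedge\omega^{n-2}\leq\coth r\cdot\Theta_\alpha\wedge\omega^{n-1}.
\]
By the coarea formula this gives $0\leq\Phi(t)\leq\coth t\cdot\Phi'(t)$. Hence $\Phi(t)/\cosh t$ is non-decreasing, and $\Phi(R_n)\geq(C_n+2)\Phi(2)$.

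We apply Proposition \ref{prop:inequality} to $\chi=\min(1,\max(0,r-1))$. Using \eqref{eq:Phi} twice and $\Phi(1)\geq0$, we obtain
\[
(C_n+1)\Phi(2)\leq c_n\int_{\{r\geq2\}}|\alpha|^2\leq c_nC_n\int_{\{1\leq r\leq2\}}|\alpha|^2\leq C_n\Phi(2).
\]
Thus $\Phi(2)=0$, and $\alpha$ vanishes on the non-empty open set $\{r>2\}$. Since $U$ is connected, $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wide}]
Combine Propositions \ref{prop:form} and \ref{prop:wide}.
\end{proof}

\subsection{Poles along the divisor.}

We now drop the hypothesis on the width. Let $\alpha$ be a square integrable closed holomorphic one-form on $U$, with values in the flat bundle associated with $(\pi,\HH)$. We study it near one component of $D$, with the notation of Section \ref{sub:tube}.

Let $T=\{r<\varepsilon\}\subset\DD$ be a thin tube around $M$. The group $P$ acts on the universal covering of $T\setminus M$. On this covering the function $\log z$ is defined, and $\mu$ adds $2\pi i$ to it. We regard $\alpha$ as an $\HH$-valued form on the covering, with $p^*\alpha=\pi(p)\alpha$ for $p\in P$.

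By the Borel functional calculus we can write
\[
\pi(\mu)=e^{2\pi iA},
\]
where $A$ is a self-adjoint operator whose spectral measure is concentrated on $[0,1)$. Since $\mu$ is central, $A$ commutes with $\pi(P)$. We put $z^A=\exp(A\log z)$. As $|z|<1$, we have
\begin{equation}\label{eq:zA}
|z|\,\|y\|\leq\|z^Ay\|\leq\|y\|\qquad(y\in\HH).
\end{equation}

\begin{lem}\label{lem:residue}
There is a holomorphic map $s:M\to(\ker A)^\perp$ such that near every point of $M$
\[
\alpha=z^A\Big(s(w)\frac{dz}{z}+\beta_0\Big),
\]
where $\beta_0$ is a holomorphic $\HH$-valued one-form without poles. If $p\in P$ has image $\gamma\in\Gamma_M$, then for a suitable branch of $\log j$
\begin{equation}\label{eq:automorphy}
s(\gamma w)=j(\gamma,w)^A\,\pi(p)\,s(w).
\end{equation}
\end{lem}

\begin{proof}
The form $\beta=z^{-A}\alpha$ is invariant under $\mu$, so it is a holomorphic form on $T\setminus M$. By \eqref{eq:zA}, the coefficients of $z\beta$ are locally square integrable on $T$. They therefore extend holomorphically across $M$.

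Write $\beta=\sum_k\beta_k\,dw_k+\beta_z\,dz$. The equation $d\alpha=0$ gives
\[
\partial_z\beta_k+z^{-1}A\beta_k-\partial_{w_k}\beta_z=0 .
\]
The coefficient of $z^{-2}$ in this equation is $(A-1)\,(z\beta_k)|_{z=0}$. Since $A-1$ is injective, $\beta_k$ has no pole. This proves the formula for $\alpha$, with $s=(z\beta_z)|_{z=0}$.

The orthogonal projections of $\alpha$ and $\beta$ to $\ker A$ coincide. This common projection is single-valued and locally square integrable, so it has no pole. Thus $s$ takes its values in $(\ker A)^\perp$.

Finally, \eqref{eq:z} gives $\gamma^*\beta=j(\gamma,\cdot)^A\pi(p)\beta$. Taking residues along $M$ we get \eqref{eq:automorphy}.
\end{proof}

Equation \eqref{eq:automorphy} says that $s$ is an automorphic form on $\DD_m$ whose weight is the operator $A$. The Wallach set of $\DD_m$ is $\{0\}\cup[\frac{m-2}{2},\infty)$, see \cite{Wallach}, \cite{VR}. Since $A$ may have continuous spectrum, we prove directly the consequence that we need.

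\begin{lem}\label{lem:wallach}
If $m\geq4$, then $s=0$.
\end{lem}

\begin{proof}
For $w\in M$, let $\nu_w$ be the spectral measure of the vector $h(w)^{A/2}s(w)$ with respect to $A$. By Lemma \ref{lem:residue} it is a finite positive measure on the open interval $(0,1)$. By \eqref{eq:h} and \eqref{eq:automorphy}, the vectors attached to $w$ and $\gamma w$ differ by the unitary operator $(j/|j|)^A\pi(p)$, which commutes with $A$. Thus $\nu_{\gamma w}=\nu_w$ for $\gamma\in\Gamma_M$, and we can define the finite measure
\[
\nu=\int_{\Gamma_M\backslash H}\nu_{gw}\,dg .
\]
It does not depend on $w$, because $H$ is transitive on $M$ and $dg$ is right invariant.

For $g\in H$, choose a branch of $\log j(g,\cdot)$ on $M$ and consider the holomorphic map
\[
s_g(w)=j(g,w)^{-A}s(gw).
\]
By \eqref{eq:h} we have $\|s_g(w)\|^2=\int h(w)^{-\lambda}d\nu_{gw}(\lambda)$. In particular this function depends only on the class of $g$ in the compact space $\Gamma_M\backslash H$, and
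\begin{equation}\label{eq:average}
\int_{\Gamma_M\backslash H}\|s_g(w)\|^2dg=\int_{(0,1)}h(w)^{-\lambda}\,d\nu(\lambda).
\end{equation}

Let $\Box=\sum_{k=1}^m\partial^2/\partial w_k^2$, and let $\overline\Box$ be the conjugate operator. The term of bidegree $(2,2)$ in the expansion of $h^{-\lambda}$ at the origin is
\[
2\lambda(\lambda+1)|w|^4-\lambda|w\cdot w|^2 .
\]
Moreover $\Box\overline\Box|w|^4=4m$ and $\Box\overline\Box|w\cdot w|^2=4m^2$. Applying $\Box\overline\Box$ to \eqref{eq:average} at $w=0$, we obtain
\[
\int_{\Gamma_M\backslash H}\|(\Box s_g)(0)\|^2dg=8m\int_{(0,1)}\lambda\Big(\lambda-\frac{m-2}{2}\Big)\,d\nu(\lambda).
\]
The left hand side is non-negative. For $m\geq4$, the integrand on the right is negative at every point of $(0,1)$. Hence $\nu=0$, and \eqref{eq:average} shows that $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $G$ does not have property (T), and let $\alpha\neq0$ be the form given by Proposition \ref{prop:form}. Since $m=n-1\geq4$, Lemmas \ref{lem:residue} and \ref{lem:wallach} give $\alpha=z^A\beta_0$ near each point of $D$. By \eqref{eq:zA} and the compactness of $X$, the function $|\alpha|$ is bounded on $U$.

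Let $\chi_k$ be the function which equals $0$ for $r\leq e^{-2k}$, equals $1$ for $r\geq e^{-k}$, and is affine in $\log r$ in between. As $D$ has real codimension two, $\int_U|d\chi_k|^2=O(1/k)$. Proposition \ref{prop:inequality} now gives $\int_U\chi_k^2|\alpha|^2\to0$. Thus $\alpha=0$, a contradiction.
\end{proof}

\section{The orbifold groups $G_N$}\label{sec:orbifold}

In this section $n\geq3$, $N\geq2$, and $D$ is any geodesic divisor.

\subsection{Projectivity.}

The following statement is a standard variant of Serre's construction \cite{Serre}. We include the proof for completeness.

\begin{prop}\label{prop:projective}
The group $G_N$ is the fundamental group of a smooth projective surface.
\end{prop}

\begin{proof}
Let $\mathcal X$ be the orbifold which appears in the proof of Proposition \ref{prop:form}. Let $\mathcal L$ be the orbifold line bundle associated with the divisor whose local equation is $t=0$. The isotropy groups act faithfully on the fibers of $\mathcal L$. The projective bundle
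\[
\mathcal W=\PP(\OO^{\oplus3}\oplus\mathcal L^{\oplus3})\to\mathcal X
\]
has simply connected fibers, so its orbifold fundamental group is $G_N$. The points of $\mathcal W$ with non-trivial isotropy are the points of $\PP(\OO^{\oplus3})\cup\PP(\mathcal L^{\oplus3})$ which lie over $D$. They form a subset of complex codimension $4$. Its complement $W^0$ is therefore a manifold with $\pi_1(W^0)=G_N$.

The isotropy groups act trivially on $\OO_{\mathcal W}(N)$. This bundle descends to the underlying complex space $W$ of $\mathcal W$, where it is relatively ample over $X$. Thus $W$ is projective. A general linear section of $W$ of dimension two is contained in $W^0$ and is smooth. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2 and 5.1]{GM}, it has the same fundamental group as $W^0$.
\end{proof}

\subsection{A rank one isometry.}

Let $\DD^0\subset\DD$ be the inverse image of $U$. Its fundamental group is the kernel of $G\to\Gamma$. The total linking number with the mirrors gives a homomorphism $\pi_1(\DD^0)\to\ZZ/N\ZZ$ which sends every meridian to $1$. It vanishes on the kernel of $G\to G_N$, so every meridian has order exactly $N$ in $G_N$.

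Let $Y$ be the metric completion of the Galois covering of $U$ with group $G_N$. It is a simply connected branched covering $\psi:Y\to\DD$, with local model $(w,t)\mapsto(w,t^N)$ over the mirrors. The map $\psi$ is $1$-Lipschitz and preserves the lengths of paths, and it is a local isometry over $\DD^0$. The group $G_N$ acts properly and isometrically on $Y$, with quotient $X$.

By a theorem of Gromov \cite[4.4]{Gromov87} (see also \cite{CD}), a branched covering of a non-positively curved manifold along a totally geodesic submanifold of codimension two is locally ${\rm CAT}(0)$. Hence $Y$ is a proper ${\rm CAT}(0)$ space. Recall that an isometry of such a space has \emph{rank one} if it has an axis which does not bound a flat half-plane. We use the fact, exploited for instance in \cite{Brady}, that a flat which crosses the branch locus transversally does not lift.

\begin{prop}\label{prop:rankone}
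The group $G_N$ contains a rank one isometry of $Y$.
\end{prop}

\begin{proof}
In this proof all mirrors are those lying over $D$, and $M$ is one of them. It meets the bidisc of Section \ref{sub:lieball} along the diagonal $t_1=t_2$. The product of the real and the imaginary diameter is therefore a maximal flat which meets $M$ only at the origin. Both are totally geodesic and their dimensions are complementary, so the intersection is transversal.

Transversal intersection is an open condition. By a result of Mostow \cite[\S8]{Mostow}, the maximal flats whose stabilizer in $\Gamma$ acts cocompactly are dense among all maximal flats. So there is such a flat $F$ which meets $M$ transversally at a point $x_0$. Its stabilizer induces on $F$ a group which contains a lattice of translations.

The intersection of $F$ with a mirror is empty or an affine subspace of $F$. The mirrors are disjoint, so $F$ is not contained in any of them, and the intersections which are lines are all parallel. Choose $\gamma\in\Gamma$ which translates $F$ in a regular direction, different from the direction of these lines. Let $c$ be an axis of $\gamma$ in $F$. We take euclidean coordinates $(t,y)$ on $F$ such that $c(t)=(t,0)$. Each horizontal line meets the mirrors in a discrete set. Since $c$ is regular, the union of the geodesics of $\DD$ parallel to $c$ is $F$.

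Choose a point $x$ of $c$ in $\DD^0$ and lift the segment $[x,\gamma x]$ to $Y$. There is an element $g\in G_N$ over $\gamma$ which sends the initial point of the lift to its end point. The translates of the lift under the powers of $g$ form a path $\tilde c$, parametrized by arc length, with $\psi\circ\tilde c=c$. Since $\psi$ is $1$-Lipschitz, $\tilde c$ is a geodesic. It is thus an axis of $g$.

Suppose that $\tilde c$ bounds a flat half-plane $\Pi=\RR\times[0,\infty)$, with $\tilde c(t)=(t,0)$. Consider the Busemann functions
\[
b_\pm(Z)=\lim_{\tau\to\infty}\big(d(Z,c(\pm\tau))-\tau\big)
\]
on $\DD$. Their sum is non-negative, and it vanishes exactly on the union of the parallels to $c$, that is, on $F$. Since $\psi$ is $1$-Lipschitz, we have
\[
b_+(\psi(t,y))\leq-t,\qquad b_-(\psi(t,y))\leq t\qquad\text{for }(t,y)\in\Pi .
\]
Both inequalities must then be equalities. So $\psi(\Pi)\subset F$, and $\psi$ preserves the coordinate $t$. The Lipschitz property along horizontal lines shows that $\psi(t,y)=(t,\phi(y))$ for some function $\phi$.

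Every horizontal line of $F$ contains points of $\DD^0$, over which $\psi$ is a local isometry. Hence $\phi$ is locally isometric, and $\phi(y)=\pm y$. Thus $\psi$ maps $\Pi$ isometrically onto a half-plane of $F$.

The interior of this half-plane contains a translate of $x_0$ under the stabilizer of $F$. A small circle in $F$ around that point is a meridian, up to orientation, and it lifts to a closed loop in $\Pi\subset Y$. This is impossible, because meridians have order $N\geq2$ in $G_N$.
\end{proof}

\begin{rem}\label{rem:nothyperbolic}
The branch locus of $Y$ consists of convex copies of $\DD_{n-1}$, and these contain flat planes. Therefore $G_N$ is not word hyperbolic.
\end{rem}

\section{Examples}\label{sec:examples}

\subsection{Congruence subgroups.}

We use the standard arithmetic construction. Consider the quadratic form
\[
q=x_1^2+\dots+x_n^2-\sqrt2\,(x_{n+1}^2+x_{n+2}^2)
\]
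over $\ZZ[\sqrt2]$. After rescaling the last two coordinates we identify its real form with the one of Section \ref{sub:lieball}. The Galois conjugate of $q$ is positive definite, so the integral points of $S$ form a cocompact lattice (see \cite{Borel}). For an integer $\ell\geq3$, the principal congruence subgroup $\Gamma(\ell)$ of this lattice is torsion-free. Let $X(\ell)=\Gamma(\ell)\backslash\DD$ and let $D(\ell)$ be the image of the mirror $M=M_{e_n}$.

\begin{prop}\label{prop:examples}
For $\ell\geq3$, the set $D(\ell)$ is a geodesic divisor of width at least $\frac12{\rm arccosh}(\ell^2/2-1)$.
\end{prop}

\begin{proof}
Let $v\neq e_n$ be in the $\Gamma(\ell)$-orbit of $e_n$ and put $t=(v,e_n)$. The conjugate form is definite, so the conjugate $t'$ of $t$ satisfies $-1\leq t'<1$. Since $t-1$ is a non-zero element of $\ell\,\ZZ[\sqrt2]$, we have $|t-1|\,|t'-1|\geq\ell^2$. Hence $|t|\geq\ell^2/2-1>1$.

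Let $Z\in M_v$ be at distance $r$ from $M$. Write $e_n=e_++e_-$, where $e_-$ lies in the negative plane spanned by the real and imaginary parts of $x(Z)$, and $e_+$ is orthogonal to this plane. By Lemma \ref{lem:distance},
\[
-(e_-,e_-)=4|z|^2/h=\sinh^2r,
\]
and therefore $(e_+,e_+)=\cosh^2r$. The unit vector $v$ is also orthogonal to the negative plane, so $|t|=|(v,e_+)|\leq\cosh r$.

Distinct mirrors in the orbit of $M$ are thus at distance at least ${\rm arccosh}(\ell^2/2-1)$ from each other. Their union is a closed invariant smooth hypersurface, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rankone}]
The first two assertions were proved in Section \ref{sec:orbifold}. A group which acts properly on a proper ${\rm CAT}(0)$ space and contains a rank one isometry is either virtually cyclic or acylindrically hyperbolic, see \cite{Sisto} and \cite[\S8]{Osin}. Since $G_N$ maps onto $\Gamma$, it is acylindrically hyperbolic.

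By Theorem \ref{thm:main}, the groups $G_N$ attached to $(X(\ell),D(\ell))$ have property (T) for all $\ell\geq3$ when $n\geq5$. By Theorem \ref{thm:wide} and Proposition \ref{prop:examples}, they have it for all large $\ell$ when $n=3$ or $4$. Every finite subgroup of $G_N$ fixes a point of $Y$, so the largest order of such a subgroup is $N$. Different values of $N$ therefore give non-isomorphic groups.
\end{proof}

\begin{rem}
The bound $n\geq3$ in Theorem \ref{thm:wide} is optimal. For $n\leq2$ the lattice $\Gamma$, which is a quotient of $G_N$, does not have property (T).

The smoothness of $D$ cannot be omitted from Theorem \ref{thm:main} either. The vectors of positive norm with coordinates in $\QQ(\sqrt2)$ define infinitely many irreducible totally geodesic divisors on $X(\ell)$, in general singular. The classes of any $b_2(X(\ell))+1$ of them are linearly dependent, so the complement of their union has positive first Betti number.
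\end{rem}

\subsection{A smooth divisor on a simply connected manifold.}

Let $n\geq5$ and $\ell>2n+2$. The reflection $\tau:(w,z)\mapsto(w,-z)$ in the vector $e_n$ normalizes $\Gamma(\ell)$ and induces an involution $\sigma$ of $X=X(\ell)$. Let $\Gamma'$ be the group generated by $\Gamma(\ell)$ and $\tau$.

An element of $\Gamma(\ell)\tau$ with a fixed point in $\DD$ is an involution, because its square lies in $\Gamma(\ell)$. If $k$ is the multiplicity of its eigenvalue $-1$, then its trace $n+2-2k$ is congruent to $n$ modulo $\ell$, and so $k=1$. It acts by a rotation on the negative plane attached to the fixed point, hence trivially. It is therefore the reflection in a positive vector, and its fixed set is a mirror. Thus the fixed locus $D'$ of $\sigma$ is a geodesic divisor, and $X/\sigma$ is a smooth projective variety.

By Armstrong's theorem \cite{Armstrong}, the group $\pi_1(X/\sigma)$ is the quotient of $\Gamma'$ by the subgroup generated by the elements with fixed points. This normal subgroup is infinite, since it contains the reflections in all the mirrors of the orbit of $M$. By the normal subgroup theorem \cite{Margulis} it has finite index, so $\pi_1(X/\sigma)$ is finite. (The same use of Armstrong's theorem is made in \cite{DR} for involutions of quotients of the bidisc.)

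Let $X'$ be the universal covering of $X/\sigma$ and let $B'\subset X'$ be the inverse image of the branch divisor. The group $\pi_1(X'\setminus B')$ is commensurable with $\pi_1(X\setminus D')$, and Theorem \ref{thm:main} gives:

\begin{prop}
For every $n\geq5$ there is a simply connected projective manifold $X'$ of dimension $n$ with a smooth divisor $B'$ such that $\pi_1(X'\setminus B')$ is infinite and has property (T).
\end{prop}

\end{document}
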